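# Small zeros of diagonal forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a diagonal form of degree $k$, with integral coefficients bounded by $A$, has a non-trivial zero of size $O(A^{1/k+\varepsilon})$ as soon as $O(k^{18})$ of its coefficients have each sign. The exponent $1/k$ is best possible, and the number of variables does not depend on $\varepsilon$. For forms of odd degree in $s$ variables we obtain a zero of size $A^{O_k(1/s)}$, an exponent of the correct order. These conclusions sharpen two theorems of Schmidt.

## 1. Introduction

It is a classical consequence of the circle method that the equation
$$a_1x_1^k+\dots+a_sx_s^k=0 \tag{1.1}$$
has a non-trivial solution in non-negative integers when $s$ is large in terms of $k$ and the integers $a_i$ are not all of one sign. The size of the least solution is a more delicate matter. Let $A\ge 1$ be an upper bound for the $|a_i|$. Pitman [16] bounded the least solution by a power of $A$. For odd $k$, Birch [1] found integral solutions of size $A^{1/k+\varepsilon}$ when $s$ is large in terms of $k$ and $\varepsilon$.

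In 1979, Schmidt proved two much stronger theorems. The first [18] supplies, for every $k$, a non-negative solution of size $A^{1/k+\varepsilon}$, provided that at least $c(k,\varepsilon)$ coefficients have each sign. The second [19] supplies, for odd $k$, an integral solution of size $A^\varepsilon$, provided that $s\ge c'(k,\varepsilon)$. The latter underlies his work [20] on inequalities of odd degree. In both theorems the number of variables required by the proof grows without bound as $\varepsilon\to0$.

We show that in the first theorem no such growth is needed, and we determine its order in the second. Throughout, $k\ge2$ and $K=C_0k^{18}$, where $C_0$ is a sufficiently large absolute constant.

**Theorem 1.** *Suppose that at least $K$ of the integers $a_i$ are positive and at least $K$ are negative. Then, for each $\varepsilon>0$, the equation (1.1) has a non-trivial solution in non-negative integers with*
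$$\max_i x_i\ll_{k,\varepsilon}A^{1/k+\varepsilon}.$$

The equation $A(x_1^k+\dots+x_K^k)=y_1^k+\dots+y_K^k$ shows that the exponent $1/k$ cannot be reduced. Theorem 1 appears to be new even for $k=2$. There, the work of Schlickewei [17] on general quadratic forms gives the exponent $1/2+O(1/n)$ when $n$ coefficients have each sign.

When $k$ is odd and negative variables are allowed, this example disappears, and one may treat systems of equations.

**Theorem 2.** *Let $k$ be odd, and suppose that $r\ge1$ and $s\ge 2Kr$. Then any $r$ equations of the shape (1.1), with integral coefficients bounded by $A$, have a common non-trivial integral solution with*
$$\max_i|x_i|\ll_{k,s}A^{Kr/s}.$$

If $p$ is prime, then in any non-trivial zero of $x_1^k+px_2^k+\dots+p^{s-1}x_s^k$ the first non-zero coordinate is divisible by $p$. For one equation, therefore, no exponent below $1/(s-1)$ is possible. Thus, for $0<\varepsilon\le 1/2$, the least number of variables that guarantees a solution of size $O(A^\varepsilon)$ lies between $1/\varepsilon$ and $K/\varepsilon+1$. Exponents of order $1/s$ were obtained by Brüdern and Dietmann [6] for almost all choices of the coefficients, whereas Theorem 2 admits no exceptions. We note that Schmidt states his bounds without implied constants. Our concern here is with the exponents.

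Theorem 2 follows from an analogue of Minkowski's theorem, in which even degrees are also permitted.

**Theorem 3.** *Let $s\ge3$, and put $L=1$ when $k$ is odd and $L=\log s$ when $k$ is even. Let $\Lambda\subseteq\mathbb Z^s$ be a lattice of rank $s-r$ and determinant $\Delta$, where $s\ge K(r+1)L$. Then $\Lambda$ contains a non-zero vector $(\pm x_1^k,\dots,\pm x_s^k)$, with integers $0\le x_i\ll_{k,s}\Delta^{KL/s}$.*

For odd $k$, this solves $r$ diagonal congruences modulo $q$ non-trivially with $|x_i|\ll q^{Kr/s}$. Likewise, on rounding coefficients in Theorem 2, one finds that $r$ real diagonal forms with bounded coefficients are simultaneously $O(P^{k-s/(Kr)})$ at some non-zero integral point with $|x_i|\le P$.

A power saving in the van der Corput property for $k$th powers would give another route to Theorems 2 and 3 in the degree concerned, by Poisson summation of a product of positive definite weights. See [10, 11] for recent work on that property for squares and cubes. Such weights give no control over the signs, and so do not yield Theorem 1. We make no use of this work. We do not know whether the $\varepsilon$ in Theorem 1, or the logarithm in Theorem 3, can be removed, and we have not tried to optimise $K$.

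The paper is arranged as follows. In section 2 we select a favourable sublattice by means of an extremal problem, and state the central result, Theorem 4. The properties of this sublattice are derived in section 3. In section 4 we bound the set of points of the dual group at which many Weyl sums are large. Sections 5 and 6 carry out the circle method, and section 7 treats the small primes. Theorems 1 to 3 are deduced in section 8.

We write $\mathbb T=\mathbb R/\mathbb Z$ and $e(z)=e^{2\pi iz}$, and $\|\theta\|$ is the distance from $\theta$ to the nearest integer. The letter $p$ denotes a prime. A statement containing $\varepsilon$ is asserted for every $\varepsilon>0$. From now on, implicit constants may depend on $k$, $s$, $\varepsilon$ and the parameters $\kappa$, $\eta$ introduced below, but never on the lattice or the coefficients.

## 2. A frame of greatest weight

Suppose that $s\ge\max\{k,3\}$, and put $\vartheta=k^{-16}$. Let $\kappa$ be the reciprocal of a natural number, and assume that either
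$$\kappa\le \vartheta/(120\log s), \tag{2.1}$$
or else
$$k\text{ is odd}\quad\text{and}\quad\kappa\le\vartheta/120. \tag{2.2}$$
In both cases $\kappa\le\vartheta/120$. Fix $\eta$ with $0<\eta<1/2$, let $P$ be sufficiently large in terms of $k,s,\kappa,\eta$, and let $U_1,\dots,U_s$ and $E$ be real numbers in $[P^\eta,P]$. Finally, let $\Lambda$ be any subgroup of $\mathbb Z^s$.

A *frame* consists of the following data:

- a set $I\subseteq\{1,\dots,s\}$;
- natural numbers $m_i$ and real numbers $X_i\ge1$ with $m_iX_i\le U_i$ $(i\in I)$;
- a subgroup $\Gamma\subseteq\mathbb Z^I$ such that, for each $\mathbf u\in\Gamma$, the vector $(m_i^ku_i)_{i\in I}$, extended by zeros, lies in $\Lambda$.

We give $\mathbb R^I$ the norm $|\mathbf u|_X=(\sum u_i^2X_i^{-2k})^{1/2}$. Write $d(\Gamma)$ for the determinant of $\Gamma$ in this norm, with $d(\{\mathbf 0\})=1$. Let $V$ be the real span of the vectors $(u_iX_i^{-k})_{i\in I}$ with $\mathbf u\in\Gamma$, equipped with the Euclidean metric. The *weight* of the frame is
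$$\Psi=N^{-1}E^{-\operatorname{rk}\Gamma}\prod_{i\in I}\bigl(X_iU_i^{-1/2}\bigr)^\kappa,\qquad\text{where}\quad N=d(\Gamma)\prod_{i\in I}X_i^k. \tag{2.3}$$
One should think of $1/N$ as the density of $\Gamma$ in the box $|u_i|\le X_i^k$. The weight rewards an increase in this density and charges a small power for any loss of range.

The empty frame has weight $1$. In a frame of weight at least $1$ one has $d(\Gamma)\le1$, so only finitely many $I$, $\mathbf m$ and $\Gamma$ occur in such frames. By compactness, therefore, some frame has greatest weight, and we call it *extremal*. This construction combines, at all places at once, the $p$-adic normalisation of Davenport and Lewis [9] with the semistability of lattices described by Grayson [12].

**Theorem 4.** *Consider an extremal frame with $I\neq\emptyset$. Let $\sigma_i\in\{1,-1\}$, and suppose that $V$ contains a point $\mathbf y$ with $\eta\le\sigma_iy_i\le1/2$ $(i\in I)$. Then there are integers $x_i$, with $1\le x_i\le X_i$, for which $(\sigma_ix_i^k)_{i\in I}\in\Gamma$.*

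No hypothesis of local solubility is needed. We fix such a frame until the end of section 7.

## 3. Consequences of extremality

We use the following standard facts (see [7]). If a lattice has successive minima $\lambda_1\le\dots\le\lambda_n$, then its determinant is $\asymp\lambda_1\cdots\lambda_n$, and it has a basis of vectors of length $O(\lambda_n)$. Moreover, a ball of radius $\asymp1$ about the origin contains $\asymp\prod_j\max\{1,1/\lambda_j\}$ of its points.

**Lemma 1.** *Let $J\subseteq I$. For $i\in I\setminus J$, let $q_i\in\mathbb N$ and $T_i\ge1$ satisfy $q_iT_i\le X_i$. Let $\Gamma'$ be a subgroup of*
$$\{\mathbf u\in\Gamma: u_i=0\ (i\in J),\ q_i^k\mid u_i\ (i\in I\setminus J)\}, \tag{3.1}$$
*and let $d'$ be its determinant in the norm $(\sum_{i\in I\setminus J}u_i^2(T_i/X_i)^{2k})^{1/2}$. Then*
$$d'\ge d(\Gamma)E^{\operatorname{rk}\Gamma-\operatorname{rk}\Gamma'}\prod_{i\in I\setminus J}(q_iT_i)^{k-\kappa}\prod_{i\in J}X_i^{k-\kappa}U_i^{\kappa/2}.$$

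*Proof.* Replace $I$ by $I\setminus J$, $m_i$ by $m_iq_i$, $X_i$ by $X_i/(q_iT_i)$, and $\Gamma$ by $\{(u_iq_i^{-k}):\mathbf u\in\Gamma'\}$. This gives a frame whose lattice has determinant $d'$. Its weight is at most $\Psi$, and this is the stated inequality. ∎

**Lemma 2.** *The following hold.*

(i) *One has $X_i\ge U_i^{1/2}$ for each $i\in I$.*

(ii) *The lattice $\Gamma$ has a basis of vectors $\mathbf u$ with $|\mathbf u|_X\ll1/E$.*

(iii) *For each $i\in I$ there is a unit vector $\mathbf y\in V$ with $y_i^2\ge1/2$.*

(iv) *Every non-zero vector in $V^\perp$ has at least $k/\kappa$ non-zero coordinates.*

*Proof.* In each application of Lemma 1, any unspecified $q_i$ or $T_i$ is $1$.

For (i), take $J=\{i\}$ and $\Gamma'=\{\mathbf u\in\Gamma:u_i=0\}$. Every point of $\Gamma\setminus\Gamma'$ has distance at least $X_i^{-k}$ from the span of $\Gamma'$, so $d'\le X_i^kd(\Gamma)$. Lemma 1 now gives $X_i^\kappa\ge U_i^{\kappa/2}$.

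For (ii), let $n=\operatorname{rk}\Gamma$, take $J=\emptyset$, and let $\Gamma'$ be generated by independent vectors attaining the first $n-1$ minima of $\Gamma$. Then $Ed(\Gamma)\le d'\ll d(\Gamma)/\lambda_n$, as required.

Next let $\mathcal T\subseteq I$, and let $\nu_1,\dots,\nu_n\in[0,1]$ be the eigenvalues of the quadratic form $\sum_{i\in\mathcal T}y_i^2$ on $V$. Take $J=\emptyset$, $\Gamma'=\Gamma$ and $T_i=2$ for $i\in\mathcal T$. Lemma 1 yields
$$\prod_{l=1}^n\bigl(1+(4^k-1)\nu_l\bigr)\ge4^{(k-\kappa)|\mathcal T|}.$$
If $\mathcal T=\{i\}$, then at most one $\nu_l$ is non-zero, and it is at least $(4^{k-\kappa}-1)/(4^k-1)\ge1/2$. This proves (iii). If $\mathcal T$ is the support of a non-zero vector in $V^\perp$, then at most $|\mathcal T|-1$ of the $\nu_l$ are non-zero. Hence $k(|\mathcal T|-1)\ge(k-\kappa)|\mathcal T|$, which is (iv). ∎

The circle method will take place on the compact group
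$$G=\{\boldsymbol\alpha\in\mathbb T^I:\boldsymbol\alpha\cdot\mathbf u=0\text{ for all }\mathbf u\in\Gamma\}.$$
Let $\mu$ be its Haar probability measure. For $\mathbf u\in\mathbb Z^I$, the integral $\int_Ge(\boldsymbol\alpha\cdot\mathbf u)\,d\mu$ is $1$ when $\mathbf u\in\Gamma$ and $0$ otherwise. Put
$$\mathfrak C=\{\boldsymbol\alpha\in G:\|\alpha_i\|\le X_i^{-k}\ (i\in I)\}.$$

**Lemma 3.** (i) *If $q_i\in\mathbb N$ and $q_i\le U_i^{1/2}$, then at most $\prod q_i^\kappa$ points $\boldsymbol\gamma\in G$ satisfy $q_i^k\gamma_i=0$ for all $i\in I$.*

(ii) *Let $J\subseteq I$, and for $i\in I\setminus J$ let $q_i\in\mathbb N$ and $T_i\ge1$ satisfy $q_iT_i\le U_i^{1/2}$. Let $\mathfrak B$ be the set of $\boldsymbol\alpha\in G$ such that $\alpha_i$ lies within $T_iX_i^{-k}$ of a multiple of $1/q_i$ for each $i\in I\setminus J$. Then*
$$\mu(\mathfrak B)\ll N^{-1}\prod_{i\in I\setminus J}(q_iT_i)^\kappa\prod_{i\in J}U_i^\kappa.$$

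(iii) *One has $\mu(\mathfrak C)\gg N^{-1}$.*

*Proof.* By Lemma 1, the subgroup of $\Gamma$ on which $q_i^k\mid u_i$ for all $i$ has index at least $\prod q_i^{k-\kappa}$. This index is the order of the image of $\Gamma$ in $\prod\mathbb Z/q_i^k\mathbb Z$. The points counted in (i) form the annihilator of that image, and (i) follows.

For (ii), put $\tau_i=(q_iT_i/X_i)^k\le1$. On $\mathfrak B$ one has $\|q_i^k\alpha_i\|\le\tau_i$ for $i\in I\setminus J$. The indicator function of $\|\theta\|\le\tau_i$ is majorised by a multiple of a Fejér kernel, with frequencies at most $1/\tau_i$ and coefficients $O(\tau_i)$. By orthogonality, $\mu(\mathfrak B)\ll W\prod_{i\in I\setminus J}\tau_i$, where $W$ counts the points of the lattice (3.1) with $|u_i|\le(X_i/T_i)^k$ for $i\in I\setminus J$.

Work in the norm of Lemma 1, and let $\Gamma'$ be generated by independent vectors attaining those successive minima of (3.1) which do not exceed $1$. Then $W\ll1/d'$, so Lemma 1 gives
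$$W\ll d(\Gamma)^{-1}\prod_{i\in I\setminus J}(q_iT_i)^{\kappa-k}\prod_{i\in J}X_i^{\kappa-k}.$$
Since $X_i\le U_i$, the bound (ii) follows from (2.3).

For (iii), note that the function $\max\{0,1-X_i^k\|\theta\|\}$ has non-negative Fourier coefficients, and that these are $\gg X_i^{-k}$ at frequencies up to $X_i^k/2$. Integrating the product of these functions over $G$, we obtain
$$\mu(\mathfrak C)\gg\operatorname{card}\{\mathbf u\in\Gamma:|\mathbf u|_X\le1/2\}\prod_{i\in I}X_i^{-k}\gg N^{-1}.\qquad∎$$

## 4. Rational approximations on a thin subgroup

Lemma 3 controls the points of $G$ near rationals with prescribed denominators. Summing it over all denominators would lose far more than the Weyl sums can recover. We therefore show that few tuples of denominators occur. The idea is that points with different denominators have many distinct sums, and Lemma 3 leaves little room for these in $G$.

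The next lemma is a variant of estimates for sums of fractions due to Bourgain, Dilworth, Ford, Konyagin and Kutzarova [5, Lemma 5], and to Bloom and Maynard [2]. Maynard [15] used a related argument for simultaneous fractional parts.

**Lemma 4.** *Let $\mathcal F$ be a set of elements of an abelian group whose orders are distinct and at most $Y$. Then the $n$-fold sumset of $\mathcal F$ has $\gg_{n,\varepsilon}Y^{-\varepsilon}|\mathcal F|^n$ elements.*

*Proof.* By Cauchy's inequality, it suffices to show that the equation
$$b_1+\dots+b_n=b_{n+1}+\dots+b_{2n}$$
has $O(Y^\varepsilon|\mathcal F|^n)$ solutions in $\mathcal F$. Given a solution, let $l_j$ be the order of $b_j$. For each non-empty $\mathcal T\subseteq\{1,\dots,2n\}$, let $D_{\mathcal T}$ be the product of $p$ over the pairs $(p,e)$, with $e\ge1$, for which $\{j:p^e\mid l_j\}=\mathcal T$. Then $l_j=\prod_{\mathcal T\ni j}D_{\mathcal T}$. Each $l_j$ divides the least common multiple of the others, so $D_{\mathcal T}=1$ when $|\mathcal T|=1$. The solution is therefore determined by the tuple $(D_{\mathcal T})_{|\mathcal T|\ge2}$.

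Project the set of these tuples onto the coordinates with $\mathcal T\ni j$. By the divisor bound, the image has $O(Y^\varepsilon|\mathcal F|)$ elements. Every coordinate occurs in at least two of the $2n$ projections. By Shearer's inequality [8], the square of the number of tuples is thus at most the product of the sizes of the projections, and the lemma follows. ∎

Put $R_i=U_i^{1/10}$, so that $R_i^5\le X_i\le R_i^{10}$. We say that $\alpha\in\mathbb T$ is *$i$-major* if
$$\alpha=\gamma+\xi X_i^{-k}, \tag{4.1}$$
where $\gamma\in\mathbb Q/\mathbb Z$ has order $q\le R_i$ and $|\xi|\le R_i$. Such a representation is unique. We call $q$ the *denominator* of $\alpha$, and put $h_i(\alpha)=\max\{q,|\xi|\}$. If $\alpha$ is not $i$-major, we put $h_i(\alpha)=R_i$.

**Lemma 5.** *Let $J\subseteq I$. Suppose that $1\le Q_i\le R_i$ for $i\in I$, with $Q_i=R_i$ for $i\in J$, and write $Q=\prod_{i\in I}Q_i$. Let $\mathfrak E$ be the set of $\boldsymbol\alpha\in G$ such that, for each $i\in I\setminus J$, the coordinate $\alpha_i$ is $i$-major and $h_i(\alpha_i)\le Q_i$. Then*
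$$\mu(\mathfrak E)\ll N^{-1}P^\varepsilon Q^{54\kappa}.$$

*Proof.* By Lemma 3(ii), the points of $\mathfrak E$ with prescribed denominators $(q_i)_{i\in I\setminus J}$ have measure $O(N^{-1}Q^{10\kappa})$. It suffices to show that $O(P^\varepsilon Q^{44\kappa})$ tuples of denominators occur.

Fix $t$ with $s2^{-t}\le\varepsilon$. For $0\le j<t$, put
$$C_j=\{i\in I\setminus J:R_i^{2^{-j-1}}<Q_i\le R_i^{2^{-j}}\},\qquad J_j=J\cup C_0\cup\dots\cup C_j,$$
and let $C_t=I\setminus J_{t-1}$. There are at most $P^\varepsilon$ choices for the denominators on $C_t$. We choose the remaining ones on $C_{t-1},\dots,C_0$ in turn.

Suppose that the denominators on $I\setminus J_j$ have been fixed, and let $M_j$ be the number of tuples $(q_i)_{i\in C_j}$ that occur with them. For each least common multiple of such a tuple, select one corresponding point $\boldsymbol\alpha\in\mathfrak E$. By the divisor bound, we select $\gg P^{-\varepsilon}M_j$ points. Their rational parts $(\gamma_i)_{i\in C_j}$, in the sense of (4.1), have distinct orders not exceeding $P^s$. Put $n=2^j$. By Lemma 4, the sums of $n$ of these rational parts take $\gg P^{-\varepsilon}M_j^n$ values. For each value, choose a corresponding sum $\boldsymbol\beta\in G$ of $n$ selected points.

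Two distinct values differ in some coordinate $i\in C_j$ by at least $Q_i^{-2n}\ge R_i^{-2}$. The corresponding points $\boldsymbol\beta$ differ in that coordinate by at least
$$R_i^{-2}-2nR_iX_i^{-k}>2X_i^{-k}.$$
The translates $\boldsymbol\beta+\mathfrak C$ are therefore disjoint.

For $i\in I\setminus J_j$, all the selected points have the same denominator $q_i$. On each translate, then, the $i$th coordinate lies within $2nQ_iX_i^{-k}$ of a multiple of $1/q_i$. Comparing parts (ii) and (iii) of Lemma 3, we deduce that
$$M_j^{2^j}\ll P^\varepsilon Q^{2\kappa}\prod_{i\in J_j}U_i^\kappa.$$

Take $2^j$th roots and multiply over $0\le j<t$. The powers of $Q$ contribute at most $Q^{4\kappa}$. An index $i\in C_l$ with $l<t$ contributes at most $U_i^{2^{1-l}\kappa}\le Q_i^{40\kappa}$, and an index $i\in J$ contributes at most $U_i^{2\kappa}=Q_i^{20\kappa}$. The number of tuples is thus $O(P^\varepsilon Q^{44\kappa})$. ∎

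## 5. Enter the circle method

For $\gamma\in\mathbb Q/\mathbb Z$ of order $q$, write
$$S(\gamma)=q^{-1}\sum_{x=1}^qe(\gamma x^k).$$
We need a bound for this sum that carries no implicit constant.

**Lemma 6.** *One has $|S(\gamma)|\le q^{-\vartheta}$.*

*Proof.* The Chinese remainder theorem gives $S(\gamma+\gamma')=S(\gamma)S(\gamma')$ when the orders are coprime, so we may suppose that $q=p^l>1$. The terms $x=1$ and $x=q$ show that
$$|S(\gamma)|\le1-2q^{-1}(1-\cos(\pi/q))\le1-4q^{-3},$$
and this suffices when $q\le k^4$.

Suppose that $q>k^4$. If $l=1$, then $|S(\gamma)|\le kp^{-1/2}\le p^{-1/4}$, by [21, Lemma 4.3]. If $l\ge2$, then the hypothesis of [21, Lemma 4.4] holds, and that lemma gives $S(\gamma)=p^{-1}S(p^k\gamma)$. The result follows by induction on $l$, since $k\vartheta\le1$. ∎

Fix a smooth function $\omega:\mathbb R\to[0,1]$, supported on $[\eta/4,1]$ and equal to $1$ on $[\eta/2,3/4]$. Define
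$$f_i(\alpha)=\sum_{x\ge1}kx^{k-1}X_i^{-k}\,\omega(x^kX_i^{-k})\,e(\sigma_i\alpha x^k),\qquad v(\xi)=\int_{\mathbb R}\omega(y)e(\xi y)\,dy.$$
By orthogonality, Theorem 4 will follow if we show that
$$\mathcal N=\int_G\prod_{i\in I}f_i(\alpha_i)\,d\mu$$
is positive.

When $\alpha$ has the form (4.1), we split the sum into residue classes modulo $q$ and compare each part with an integral. This gives
$$f_i(\alpha)=S(\sigma_i\gamma)v(\sigma_i\xi)+O\bigl(q(1+|\xi|)X_i^{-1}\bigr). \tag{5.1}$$

**Lemma 7.** *Uniformly for $\alpha\in\mathbb T$, one has $f_i(\alpha)\ll h_i(\alpha)^{-\vartheta}$.*

*Proof.* For $i$-major $\alpha$, this follows from (5.1), Lemma 6 and the bound $v(\xi)\ll(1+|\xi|)^{-1}$. Otherwise, Dirichlet's theorem provides coprime $a$ and $q$ with $R_i<q\le X_i^k/R_i$ and $|\alpha-a/q|\le q^{-2}$. For such an approximation one has
$$\sum_{x\le Y}e(\alpha x^k)\ll Y^{1+\varepsilon}(q^{-1}+Y^{-1}+qY^{-k})^{1/(k(k-1))}.$$
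This is Weyl's inequality when $k=2$, and a consequence of Vinogradov's mean value theorem when $k\ge3$ (see [4] and [3, Theorem 5]). Partial summation gives $f_i(\alpha)\ll X_i^\varepsilon R_i^{-1/(k(k-1))}\ll R_i^{-\vartheta}$. ∎

Put $H=P^{\eta/(20s)}$, and note that $H<R_i$. The major arcs $\mathfrak M$ consist of the points $\boldsymbol\alpha\in G$ with $h_i(\alpha_i)\le H$ for all $i\in I$. The minor arcs are $\mathfrak m=G\setminus\mathfrak M$.

A dyadic dissection divides $\mathfrak m$ into $O((\log P)^s)$ parts. Each part lies in a set $\mathfrak E$ of the kind considered in Lemma 5, with $Q>H$, and on it one has $h_i(\alpha_i)>Q_i/2$ for all $i$. By Lemmata 5 and 7, each part contributes $O(N^{-1}P^\varepsilon Q^{54\kappa-\vartheta})$. Since $54\kappa\le\vartheta/2$, we conclude that
$$\int_{\mathfrak m}\prod_{i\in I}|f_i(\alpha_i)|\,d\mu\ll N^{-1}H^{-\vartheta/3}. \tag{5.2}$$

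## 6. The major arcs

Let $\boldsymbol\alpha\in\mathfrak M$, and write $\alpha_i=\gamma_i+\xi_iX_i^{-k}$ as in (4.1). If $\mathbf u$ belongs to the basis supplied by Lemma 2(ii), then
$$\boldsymbol\gamma\cdot\mathbf u+\sum_{i\in I}\xi_iu_iX_i^{-k}\equiv0\pmod 1.$$
The first term has denominator at most $H^s$, and the second is $O(H/E)$. Since $H^{s+1}=o(E)$, the first term is zero modulo $1$, and the second vanishes. Hence $\boldsymbol\gamma\in G$ and $\boldsymbol\xi\in V^\perp$. Conversely, any such pair with $\operatorname{ord}\gamma_i\le H$ and $|\xi_i|\le H$ gives a point of $\mathfrak M$.

Thus $\mathfrak M$ is a disjoint union of translates of a neighbourhood of $\mathbf 0$ in $G$, parametrised by $\boldsymbol\xi\in V^\perp$ with $|\xi_i|\le H$. On this neighbourhood, translation invariance gives $d\mu=c\,d\boldsymbol\xi$ for some $c>0$. Here $d\boldsymbol\xi$ is Lebesgue measure on $V^\perp$, interpreted as a unit mass if $V^\perp=\{\mathbf 0\}$. The set $\mathfrak C$ corresponds to $|\xi_i|\le1$, so Lemma 3(iii) shows that $c\gg N^{-1}$.

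There are at most $H^{2s}$ translates, and $X_i\ge P^{\eta/2}$. From (5.1) we therefore obtain
$$\int_{\mathfrak M}\prod_{i\in I}f_i(\alpha_i)\,d\mu=c\bigl(\mathfrak S\mathfrak J+O(P^{-\eta/4})\bigr), \tag{6.1}$$
where
$$\mathfrak S=\sum_{\substack{\boldsymbol\gamma\in G\\ \operatorname{ord}\gamma_i\le H}}\ \prod_{i\in I}S(\sigma_i\gamma_i),\qquad \mathfrak J=\int_{\substack{\boldsymbol\xi\in V^\perp\\|\xi_i|\le H}}\ \prod_{i\in I}v(\sigma_i\xi_i)\,d\boldsymbol\xi.$$

By the rapid decay of $v$ and Fourier inversion,
$$\mathfrak J=\int_V\prod_{i\in I}\omega(\sigma_iy_i)\,d\mathbf y+O(H^{-1}).$$
The integrand equals $1$ on the ball of radius $\eta/2$ about the point given in Theorem 4. Hence $\mathfrak J\gg1$.

We turn to $\mathfrak S$. For $p\le H$, let $p^l$ be the largest power of $p$ not exceeding $H$, and put
$$G_p=\{\boldsymbol\gamma\in G:p^l\boldsymbol\gamma=\mathbf 0\},\qquad\chi_p=\sum_{\boldsymbol\gamma\in G_p}\prod_{i\in I}S(\sigma_i\gamma_i).$$
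By orthogonality, $\chi_p$ is $|G_p|$ times the probability that $(\sigma_ix_i^k)\in\Gamma+p^l\mathbb Z^I$, where the $x_i$ are independent and uniform modulo $p^l$. In particular, $\chi_p\ge0$.

Define the *length* $w(\boldsymbol\gamma)$ of $\boldsymbol\gamma\in G_p$ by $p^{w(\boldsymbol\gamma)}=\prod_i\operatorname{ord}\gamma_i$. By Lemma 3(i), at most $(w+1)^sp^{\kappa w}$ points have length $w$. Applied to the cyclic group generated by $\boldsymbol\gamma\ne\mathbf 0$, the same lemma shows that $w(\boldsymbol\gamma)\ge1/\kappa$. Since $\vartheta/\kappa\ge120$, it follows that
$$\sum_{\boldsymbol\gamma\in G_p\setminus\{\mathbf 0\}}p^{-\vartheta w(\boldsymbol\gamma)/2}\le\sum_{w\ge1/\kappa}(w+1)^sp^{-\vartheta w/4}\ll p^{-2}. \tag{6.2}$$
Lemma 6 now gives $\chi_p=1+O(p^{-2})$.

When $\prod_{p\le H}\chi_p$ is multiplied out, every term of $\mathfrak S$ appears once, and each remaining term has $\prod_i\operatorname{ord}\gamma_i>H$. By Lemma 6 and (6.2), therefore,
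$$\Bigl|\mathfrak S-\prod_{p\le H}\chi_p\Bigr|\le H^{-\vartheta/2}\prod_{p\le H}\sum_{\boldsymbol\gamma\in G_p}p^{-\vartheta w(\boldsymbol\gamma)/2}\ll H^{-\vartheta/2}. \tag{6.3}$$

**Lemma 8.** *For each $p\le H$, one has $\chi_p\gg_p1$.*

We postpone the proof to the next section. Lemma 8, the estimate $\chi_p=1+O(p^{-2})$ and (6.3) together show that $\mathfrak S\gg1$. Then (5.2) and (6.1) give $\mathcal N\gg N^{-1}$, and Theorem 4 follows.

## 7. Two ways with the small primes

*The proof of Lemma 8 subject to (2.1).* We adapt Karger's contraction argument for counting small cuts in a graph (see [14]). Fix an integer $w\ge1/\kappa$, and put $u=\kappa w\ge1$. Let $F(n)$ be the greatest number of points of length $w$ in a subgroup of $G_p$ of order at most $p^n$. Trivially $F(n)\le p^n$.

Let $\mathcal K$ be a subgroup of order $p^n$, with $n>2u$. Let $\Omega$ be the set of pairs $(i,e)$, with $e\ge1$, such that $\operatorname{ord}\gamma_i\ge p^e$ for some $\boldsymbol\gamma\in\mathcal K$. Lemma 3(i) shows that
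$$n\le\kappa|\Omega|. \tag{7.1}$$
Each pair $(i,e)\in\Omega$ defines a proper subgroup $\{\boldsymbol\gamma\in\mathcal K:\operatorname{ord}\gamma_i<p^e\}$. A point of length $w$ lies in this subgroup for all but $w$ of the pairs. Counting incidences, we find that
$$F(n)\le(1-u/n)^{-1}F(n-1)\le\exp(2u/n)F(n-1)\qquad(n>2u).$$

All points of length $w$ lie in the subgroup killed by $p^w$. For this subgroup $|\Omega|\le sw$, so by the argument giving (7.1) its order is at most $p^{su}$. The number of points of length $w$ in $G_p$ is therefore at most
$$p^{2u}\exp\Bigl(2u\sum_{2u<n\le su}\frac1n\Bigr)\le(ps)^{2\kappa w}\le p^{5\kappa w\log s}\le p^{\vartheta w/2}.$$
By Lemma 6 and (2.1), and since $s\ge k$, we conclude that
$$|\chi_p-1|\le\sum_{w\ge1/\kappa}2^{-\vartheta w/2}\le4\vartheta^{-1}2^{-60\log s}\le4k^{16}s^{-41}<\tfrac12.\qquad∎$$

*The proof of Lemma 8 subject to (2.2).* Now $k$ is odd, so $S$ is real and even, and the signs $\sigma_i$ may be ignored. We use a positive definite weight, in the spirit of Kamae and Mendès France [13]. Put $\rho=p^{-\vartheta/2}$, and for $\gamma$ of $p$-power order define
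$$M(\gamma)=(1-\rho)\sum_{j\ge0}\rho^jS(p^{jk}\gamma).$$
Let $j_0$ be the least $j$ with $p^{jk}\gamma=0$. For $1\le t\le j_0$, the order of $p^{(j_0-t)k}\gamma$ is at least $p^t$. Lemma 6 therefore gives
$$M(\gamma)\ge\rho^{j_0}-(1-\rho)\sum_{t\ge1}\rho^{j_0-t}\rho^{2t}=(1-\rho)\rho^{j_0}\ge0.$$
Since $M(0)=1$, it follows that
$$1\le\sum_{\boldsymbol\gamma\in G_p}\prod_{i\in I}M(\gamma_i)=(1-\rho)^{|I|}\sum_{\mathbf j\ge\mathbf 0}\rho^{|\mathbf j|}\chi(\mathbf j), \tag{7.2}$$
where $|\mathbf j|=\sum j_i$ and
$$\chi(\mathbf j)=\sum_{\boldsymbol\gamma\in G_p}\prod_{i\in I}S(p^{j_ik}\gamma_i).$$

The number $\chi(\mathbf j)$ has the same interpretation as $\chi_p$, with the $p$-adic integers $x_i$ now conditioned on $p^{j_i}\mid x_i$. Hence $0\le\chi(\mathbf j)\le p^{|\mathbf j|}\chi_p$.

For a second bound, sort the points $\boldsymbol\gamma$ according to the orders $p^{e_i}$ of $p^{j_ik}\gamma_i$. Lemma 3(i), with $q_i=p^{\min\{l,\,j_i+e_i\}}$, and Lemma 6 give
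$$\chi(\mathbf j)\le\sum_{\mathbf e\ge\mathbf 0}p^{\kappa(|\mathbf j|+|\mathbf e|)-\vartheta|\mathbf e|}\ll p^{\kappa|\mathbf j|}.$$
Now $\rho p^\kappa\le2^{-\vartheta/4}$, so there is a constant $D\ll1$ such that the terms with $|\mathbf j|>D$ contribute at most $1/2$ to (7.2). The remaining terms contribute at most $p^D\chi_p$. Thus $\chi_p\ge\frac12p^{-D}$. ∎

## 8. Bringing in the harvest

It remains to choose the parameters so that an extremal frame is non-empty and contains a suitable real point.

*The proof of Theorem 3.* Take $\kappa^{-1}=\lceil120L/\vartheta\rceil$. Our hypotheses ensure that $s\ge k$, that $\kappa s\ge8kr$, and that $8/\kappa\le KL$. Let $\eta\le\kappa/4$ be sufficiently small in terms of $s$, and put
$$P=P_0\Delta^{8/(\kappa s)},\qquad U_i=P,\qquad E=P^{\kappa/4},$$
where $P_0$ is a large constant.

The frame with $I=\{1,\dots,s\}$, $m_i=1$, $X_i=P$ and $\Gamma=\Lambda$ has $N=\Delta P^{kr}$. Its weight is therefore at least $\Delta^{-1}P^{\kappa s/4-kr}>1$, and so an extremal frame is non-empty.

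Choose $\mathbf y$ at random in the ball of radius $1/2$ about the origin in $V$. By Lemma 2(iii), each event $|y_i|<\eta$ has probability $O_s(\eta)$. Some $\mathbf y$ avoids all of them, and we take $\sigma_i$ to be the sign of $y_i$. Theorem 4 now provides a non-zero point $(\sigma_i(m_ix_i)^k)$ of $\Lambda$ with $m_ix_i\le P$. ∎

*The proof of Theorem 2.* The integral solutions of the associated linear equations form a lattice of rank at least $s-r$ and determinant at most $(\sqrt sA)^r$. Apply Theorem 3, and absorb the signs into the odd powers. ∎

For Theorem 1 the signs are prescribed. We must show that passing to an extremal frame introduces no new linear equation, since such an equation might have no positive solution. We use the following observation, valid for any frame. If $\mathcal T\subseteq I$ supports no non-zero vector of $V$, then
$$N\ge\prod_{i\in\mathcal T}X_i^k. \tag{8.1}$$
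To see this, enlarge $\mathcal T$, preserving this property, until $|\mathcal T|=|I|-\operatorname{rk}\Gamma$. Then $\Gamma$ projects injectively onto a subgroup of finite index in $\mathbb Z^{I\setminus\mathcal T}$. Projection does not increase the determinant, so $d(\Gamma)\ge\prod_{i\in I\setminus\mathcal T}X_i^{-k}$, and (8.1) follows.

*The proof of Theorem 1.* We may suppose that $\varepsilon\le1$, that $A$ is large in terms of $k$ and $\varepsilon$, and that no coefficient vanishes. Put $n=\lfloor K/2\rfloor$ and $\kappa^{-1}=\lceil120\vartheta^{-1}\log(3n)\rceil$. Since $C_0$ is large, we have $n\ge6k/\kappa$.

Let $\mathcal B$ be a set of $n$ indices for which the $|a_i|$ are least, and put $B=\max_{i\in\mathcal B}|a_i|$. From the other indices choose a set $\mathcal A^+$ of $n$ with positive coefficients, and a set $\mathcal A^-$ of $n$ with negative coefficients. Write $\mathcal A=\mathcal A^+\cup\mathcal A^-$. Set all remaining variables equal to zero, so that now $s=3n$.

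For $i\in\mathcal A$, we replace $x_i$ by $c_ix_i$, where $c_i=\lfloor(A/|a_i|)^{1/k}\rfloor\le(A/B)^{1/k}$. We may then assume that $2^{-k}A\le|a_i|\le A$ for $i\in\mathcal A$. Put
$$Z=A^\varepsilon,\qquad U_i=(AZ)^{1/k}\quad(i\in\mathcal B),\qquad U_i=(BZ)^{1/k}\quad(i\in\mathcal A).$$
It suffices to find a non-trivial solution with $0\le x_i\le U_i$, for the original variables are then at most $(AZ)^{1/k}$.

Take $P=A$, $E=Z^{1/(2s)}$, $\eta=\varepsilon/(2^{k+2}s)$ and $\Lambda=\{\mathbf u\in\mathbb Z^s:\mathbf a\cdot\mathbf u=0\}$. The frame with all indices present, $m_i=1$, $X_i=U_i$ and $\Gamma=\Lambda$ has
$$N=\Bigl(\sum_i a_i^2U_i^{2k}\Bigr)^{1/2}\Big/\gcd(a_1,\dots,a_s)\ll ABZ.$$
Now consider an extremal frame. Put $t_i=U_i/X_i$ for $i\in I$, put $t_i=U_i^{1/2}$ for $i\notin I$, and write $\Theta=\prod_{i=1}^st_i^\kappa$. By Lemma 2(i), we have $1\le t_i\le U_i^{1/2}$. Comparing the weights of the two frames gives
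$$N\Theta\ll ABZE^s=ABZ^{3/2}. \tag{8.2}$$
The space $V$ lies in the hyperplane
$$\sum_{i\in I}b_iy_i=0,\qquad\text{where}\quad b_i=a_i(m_iX_i)^k\ne0. \tag{8.3}$$

We show first that few variables are discarded. If $\mathcal B\cap I$ were empty, then $\Theta\ge(AZ)^3$. This contradicts (8.2), since $N\ge1$ by (8.1). We may therefore choose $j\in\mathcal B\cap I$ with $t_j=\min_{i\in\mathcal B}t_i$, and then $t_j^{2k}\le\Theta$. By (8.3), no non-zero vector of $V$ is supported on $\{j\}$, so (8.1) gives
$$N\ge AZt_j^{-k}\ge AZ\Theta^{-1/2}.$$
From (8.2) we infer that $\Theta\le(BZ)^2$. Each index outside $I$ contributes a factor at least $(BZ)^{\kappa/(2k)}$ to $\Theta$. Hence there are at most $4k/\kappa$ such indices.

We show next that $V$ is the whole of the hyperplane (8.3). If not, there is a non-zero $\boldsymbol\xi\in V^\perp$ with $\xi_j=0$. By Lemma 2(iv), its support contains a set $J$ of exactly $k/\kappa$ indices. Choose $i\in J$ with $t_i$ least. Since $\mathcal B\setminus J$ has at least $k/\kappa$ elements, we have
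$$t_i^kt_j^k\le\prod_{l\in J}t_l^\kappa\prod_{l\in\mathcal B\setminus J}t_l^\kappa\le\Theta.$$
A vector of $V$ supported on $\{i,j\}$ is orthogonal to $\boldsymbol\xi$ and satisfies (8.3), and so it vanishes. Thus (8.1) yields
$$N\Theta\ge(t_iX_i)^k(t_jX_j)^k=U_i^kU_j^k\ge ABZ^2.$$
This contradicts (8.2), because $Z$ is large.

It follows that, for the given $\Gamma$ and $\mathbf m$, the quantity $N$ is a fixed multiple of $(\sum_{i\in I}b_i^2)^{1/2}$ as the $X_i$ vary. Let $J'$ be the set of $i\in I$ with $m_iX_i<U_i$. If we multiply $X_i$ by a number $\tau$ slightly larger than $1$ for each $i\in J'$, we obtain another frame. Its weight is at least $\tau^{\kappa|J'|-k}\Psi$, and so $|J'|\le k/\kappa$.

We have now shown that all but at most $5k/\kappa<n$ indices lie in $I$ and satisfy $m_iX_i=U_i$. Among these there are indices $i^+\in\mathcal A^+$ and $i^-\in\mathcal A^-$, and for them
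$$b_{i^+}\ge2^{-k}ABZ,\qquad b_{i^-}\le-2^{-k}ABZ.$$
Meanwhile $|b_i|\le ABZ$ for every $i\in I$. Start from the point with all coordinates equal to $\eta$. By increasing one of $y_{i^+}$ and $y_{i^-}$ by at most $2^ks\eta$, we reach the hyperplane (8.3). The resulting point lies in $V$ and satisfies $\eta\le y_i\le1/2$ for all $i\in I$.

Theorem 4, with every $\sigma_i=1$, now supplies positive integers $x_i\le X_i$ with $\sum_{i\in I}a_i(m_ix_i)^k=0$. Since $m_ix_i\le U_i$, the proof of Theorem 1 is complete. ∎
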